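\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{IntroQ}[IntroThm]{Question}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\sN}{\mathcal N}
\newcommand{\sL}{\mathcal L}
\newcommand{\sP}{\mathcal P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fo}{\mathfrak o}
\newcommand{\bN}{\mathbf N}
\newcommand{\Ser}{\mathsf S}
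\newcommand{\Tail}{\mathsf T}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\DMT}{DMT}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Mixed Tate motives over henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tate motive, bar construction, multiple polylogarithm, Steinberg module}
\subjclass[2020]{Primary 14F42, 19E15; Secondary 11G55, 12J10}

\begin{abstract}
Let $F$ be a henselian valued field of mixed characteristic containing infinitely many roots of unity. We show that the bar construction on the motivic algebra of $F$ has no cohomology in positive degrees. Thus the $K(\pi,1)$ conjecture for $F$ follows from Beilinson-Soul\'e vanishing. We also prove, unconditionally, Goncharov's universality and freeness conjectures for the motivic Lie coalgebra of $F$.
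\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In \cite{BK}, S. Bloch and I. Kriz attached to a field $F$ a commutative differential graded algebra (cdga) $\sN(F)$ whose cohomology is the rational motivic cohomology of $F$. By a theorem of M. Spitzweck (see \cite{LeH}), the finite cell modules over $\sN(F)$ give the triangulated category $\DMT(F)$ of Tate motives. Let $V$ be the graded space of generators of a minimal model of $\sN(F)$. Its degree one part $\sL(F):=V^1$ is the \emph{motivic Lie coalgebra} of $F$, and one expects that there are no generators in other degrees.

This expectation has two halves. The vanishing of $V^i$ for $i\le0$ is the Beilinson-Soul\'e conjecture. It provides a $t$-structure on $\DMT(F)$, with heart the category $\MT(F)$ of mixed Tate motives \cite{LeT}. The vanishing of $V^i$ for $i\ge2$ is what the $K(\pi,1)$ conjecture of A. Beilinson and Bloch-Kriz adds to this. Given the first half, it says that $\DMT(F)$ is the derived category of $\MT(F)$ \cite{KM}. It also makes sense by itself, and when it holds we call $\sN(F)$ \emph{bar connective}. See L. Positselski \cite{Po} for a discussion in terms of ``silly filtrations''.

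A. Goncharov has made two further conjectures on $\sL(F)$. The \emph{universality conjecture} \cite[conjecture~17]{GoICM} says that $\sL(F)$ is spanned by multiple polylogarithms with arguments in $F$. The \emph{freeness conjecture} \cite{GoGal} says that the quotient of $\sL(F)$ by its weight one part is cofree.

For a number field, bar connectivity and freeness follow from A. Borel's computation of the $K$-groups \cite{Bo}. Universality in this case was proved recently by A. Kupers, D. Rudenko and I. Sierra \cite{KRS2}, using the cohomology of arithmetic groups. For general fields, motivic cohomology has been compared with polylogarithmic complexes in weight at most three \cite{KRS1} and next to the Milnor degree \cite{Bol}. For quadratically closed fields, S. Charlton, H. Gangl, D. Radchenko and Rudenko \cite{CGRR} showed that the depth one case of Goncharov's depth conjecture would make the Lie coalgebra of multiple polylogarithms cofree modulo weight one.

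Here we prove all three conjectures, in all weights, for a class of fields whose $K$-groups are not known. Our main result is the following (corollaries~\ref{cor:main}, \ref{cor:derived} and \ref{cor:Ft}; theorem~\ref{thm:main} is the general criterion).

\begin{IntroThm}\label{thm:intro}
Let $F$ be a field of characteristic zero which is henselian for a valuation of positive residue characteristic. Suppose that $F$ contains infinitely many roots of unity. Then
\begin{enumerate}
\item $\sN(F)$ and $\sN(F(t))$ are bar connective;
\item $\sL(F)$ is spanned by multiple polylogarithms with arguments in $F$;
\item $\sL(F)/\sL_1(F)$ is a cofree Lie coalgebra.
\end{enumerate}
If moreover $F$ satisfies Beilinson-Soul\'e vanishing, then $\DMT(F)$ is equivalent to $D^b(\MT(F))$.
\end{IntroThm}

Examples are the complete valued extensions of $\Q_p^{\rm nr}$ or of $\Q_p(\mu_{p^\infty})$, and the henselization of a function field over $\Q^{\rm ab}$ or $\mathbb C$ at any valuation of residue characteristic $p$. Every field of characteristic $p$ occurs as a residue field, and the groups $F^\times/F^{\times m}$ may be infinite for all $m>1$.

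The proof has three parts. We present multiple polylogarithms by Goncharov's correlators $C(x_0,\ldots,x_n)\in\sL_n(F)$, which we construct in section~\ref{sec:cor} without any vanishing hypothesis. Let $\sP$ be their span in weights $\ge2$.

The first part, in section~\ref{sec:av}, is the only place where the valuation enters. We show that if $\mu_M\subset F$, then $\sP$ is spanned by the correlators $C(0,b_1^M,\ldots,b_n^M)$. For this we use the decomposition relation of Kupers-Rudenko-Sierra \cite{KRS1}. It writes $C(x)-C(y)$ as a sum, over trees, of correlators in the ratios $(x_i-x_j)/(y_i-y_j)$ along the edges. We apply a linear form and integrate over $y$ for a $p$-adic Haar measure. For each tree, the differences along the edges are then independent and their distribution is invariant under $\mu_M$. The distribution relation turns each term into one with $M$th power arguments.

The second part, in section~\ref{sec:free}, deduces that $\sP$ is cofree. As in \cite{CGRR}, we use correlators with a long block of zeros, whose cobracket is deconcatenation to leading order, and we separate weights by distribution relations. In place of the depth filtration we use a filtration by infinite series of such correlators. Its associated graded is a quotient of a cofree Lie coalgebra, and no form of the depth conjecture is needed.

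The third part, in section~\ref{sec:rank}, holds for any field of characteristic zero. We use the rank filtration on $K$-theory to show that cohomology classes can contribute only polylogarithms to $V$, even after the weight one generators have been killed. Section~\ref{sec:main} combines these facts by an induction on the weight.

We should be clear about what remains open. We prove nothing about Beilinson-Soul\'e vanishing. The theorem does not apply to $\Q_p$, which has too few roots of unity for the second part, nor to $\mathbb C(x,y)$, where we cannot carry out the first. By theorem~\ref{thm:main}, a positive answer to the following question would give all three conjectures for every field containing $\Q^{\rm ab}$.

\begin{IntroQ}
Let $F\supset\Q^{\rm ab}$ be a field and let $M\ge2$. Is every correlator of weight $n\ge2$ over $F$ a linear combination of the $C(0,b_1^M,\ldots,b_n^M)$, $b_i\in F$?
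\end{IntroQ}

\section{Minimal models and motivic cohomology}

We begin with notation and some standard facts. All coefficients are rational and all fields have characteristic zero, residue fields of valuations excepted.

\subsection{Minimal models}
A \emph{cdga} is a commutative dg algebra $A=\Q\oplus\bigoplus_{n\ge1}A(n)$ with an additional grading by the \emph{weight} $n$. The complexes $A(n)$ may be unbounded. We work in the $\infty$-category obtained by inverting quasi-isomorphisms, and tensor products are derived.

By induction on the weight, $A$ has a \emph{minimal model} $(\Sym V,d)$, where $V=\bigoplus_{i\in\Z,\,n\ge1}V^i(n)$ and $dV\subset\Sym^{\ge2}V$. The space $V$ is the cohomology of the complex $L(A)$ of derived indecomposables. There is a natural map $A(n)\to L(A)(n)$, given on the minimal model by projection to $V$. A map $A\to B$ gives a distinguished triangle
\begin{equation}\label{eq:tri}
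L(A)\to L(B)\to L(B\otimes_A\Q)\to L(A)[1].
\end{equation}

\begin{definition}
$A$ is \emph{bar connective} if $V^i=0$ for all $i\ge2$.
\end{definition}

The bar construction $\Q\otimes_A\Q$ has cohomology $\Sym(V[1])$, so the condition says that it has no cohomology in positive degrees. In particular, a cdga with no cohomology in degrees $\ge2$ is bar connective.

The component $V^1\to\Lambda^2V^1$ of $d$ makes $\sL(A):=V^1$ a Lie coalgebra, functorially in $A$. We write $\delta$ for the cobracket, $\sL_n(A)$ for the weight $n$ part, and $\fg(A):=\bigoplus_n\sL_n(A)^\vee$ for the dual Lie algebra. The \emph{symbol} of $\xi\in\sL_n(A)$ is its $(n-1)$-fold cobracket, viewed in $\sL_1(A)^{\otimes n}$ modulo shuffles. It is the restriction of $\xi$ to the subalgebra generated by $\fg_1(A)$.

Finally, put $\bar A:=A\otimes_{\Sym A(1)}\Q$. A minimal model of $\bar A$ is obtained from $\Sym V$ by setting $V(1)=0$.

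\subsection{The motivic algebra}
By a \emph{scheme} we mean a connected noetherian scheme which is a filtered limit of smooth affine $\Q$-schemes. We use the rational motives and six operations of \cite{CD}. Set
\[
\sN(Y):=\bigoplus_{n\ge0}R\Gamma(Y,\Q(n)),\qquad \sL(Y):=\sL(\sN(Y)),\qquad \fg(Y):=\fg(\sN(Y)).
\]
Thus $\sL_1(Y)=\sO(Y)^\times\otimes\Q$. These constructions $\sN$ and $\sL$ take filtered limits of schemes to colimits. By \cite{Bo}, $\sN(\Q)(n)$ has cohomology only in degree one for $n\ge1$. Hence $L(\sN(\Q))$ is concentrated in degree one.

\subsection{Specialization}\label{subsec:sp}
We recall the tangential base-point (cf.\ \cite{Ay,LeTub}). Let $i$ and $j$ be the inclusions of $0$ and $\G_m$ in $\A^1=\Spec\Q[t]$. By purity and homotopy invariance, the natural map from the cohomological motive of $\G_m$ to $i^*j_*\Q$ is an isomorphism of commutative algebras.

Let $W\to\A^1$ be a limit of smooth morphisms, with connected non-empty fiber $W_0$ over $0$. Restricting $j_*\Q$ to $W_0$ and using smooth base-change gives a map of cdgas
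\[
\sN(W\setminus W_0)\to\sN(W_0\times\G_m),
\]
natural in $W$. It sends $t$ to $t$, and on $\sN(W)$ it is the restriction to $W_0$. Evaluating at $1\in\G_m$ we obtain
\[
\spe:\sN(W\setminus W_0)\to\sN(W_0).
\]
Since $\fg(W_0\times\G_m)=\fg(W_0)\times\Q$, the image of the induced map $\fg(W_0)\to\fg(W\setminus W_0)$ commutes with the weight one element ``order of vanishing along $W_0$''.

\section{Correlators}\label{sec:cor}

Correlators were introduced by Goncharov \cite{GoCor}; see also \cite{CMRR}. We need them in $\sL(Y)$ for schemes not known to satisfy Beilinson-Soul\'e vanishing, so we derive their properties from the beginning.

\subsection{The punctured line}
Let $A\subset\sO(Y)$ be a finite non-empty set such that differences of distinct elements are units. Let $X\subset\A^1_Y$ be the complement of the sections $z=a$, $a\in A$. Let $\ff_A$ be the free Lie algebra on generators $\gamma_a$ of weight one, and put $\gamma_\infty:=-\sum_a\gamma_a$.

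The next lemma is a Lie algebra form of the exact sequence of H. Esnault and M. Levine \cite{EL}. We use their description of the kernel by means of the algebra $\sN(X)\otimes_{\sN(Y)}\Q$.

\begin{lemma}\label{lem:line}
There is an exact sequence
\[
0\to\ff_A\to\fg(X)\to\fg(Y)\to0,
\]
in which $\gamma_a$ maps to the order of vanishing along $z=a$. For $a\in A\cup\{\infty\}$ there is a Lie algebra section $\sigma_a$ whose image commutes with $\gamma_a$. If $D\in\fg_n(Y)$ and $n\ge2$, then $\sigma_aD$ is the only lift of $D$ commuting with $\gamma_a$.
\end{lemma}

\begin{proof}
By localization, $\sN(X)$ is the free $\sN(Y)$-module on $1$ and the classes of the units $z-a$. So $\sN(X)\otimes_{\sN(Y)}\Q$ is $\Q\oplus\Q^A[-1]$ with trivial product. Its minimal model is generated in degree one, with Lie algebra $\ff_A$.

Specialization with respect to $t=z-a$, or $t=1/z$, gives retractions of $\sN(Y)\to\sN(X)$. These split the triangle \eqref{eq:tri} and give the $\sigma_a$. Uniqueness holds because the centralizer of $\gamma_a$ in $\ff_A$ is $\Q\gamma_a$.
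\end{proof}

Put $u_a(D):=\sigma_aD-\sigma_\infty D\in\ff_A$, and let $D$ act on $\ff_A$ by the bracket with $\sigma_\infty D$. This is an action by special derivations in the sense of \cite{Dr}:
\begin{gather}
D\gamma_a=[\gamma_a,u_a(D)],\qquad\sum_{a\in A}[\gamma_a,u_a(D)]=0,\label{eq:special}\\
u_a([D,D'])=D\,u_a(D')-D'u_a(D)+[u_a(D),u_a(D')].\label{eq:bracket}
\end{gather}
In weight one, $u_a(D)=\sum_{b\ne a}D(a-b)\gamma_b$.

\subsection{Definition and first properties}
Call $x=(x_0,\ldots,x_n)\in\sO(Y)^{n+1}$ \emph{admissible} if each $x_i-x_j$ is zero or a unit, and \emph{non-constant} if the $x_i$ are not all equal.

\begin{definition}
Let $x$ be admissible and let $A$ contain the $x_i$. The \emph{correlator} $C(x)\in\sL_n(Y)$ is the element whose value on $D\in\fg_n(Y)$ is the coefficient of the word $\gamma_{x_1}\cdots\gamma_{x_n}$ in $u_{x_0}(D)$.
\end{definition}

This is an element of $\sL_n(Y)$, since the $\sigma_a$ are dual to maps $\sL(X)\to\sL(Y)$. In weight one, $C(a,b)$ is the class of $a-b$, or zero if $a=b$. By the uniqueness in lemma~\ref{lem:line}, $C(x)$ does not depend on $A$ and is compatible with base-change.

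\begin{lemma}\label{lem:basic}
Let $n\ge2$.
\begin{enumerate}
\item $C(x)$ is invariant under cyclic permutations and under affine maps $z\mapsto\alpha z+\beta$. It vanishes if at least $n$ of the $x_i$ are equal.
\item With indices modulo $n+1$,
\[
\delta C(x)=\sum_{j=0}^n\sum_{i=1}^{n-1}C(x_j,\ldots,x_{j+i})\wedge C(x_j,x_{j+i+1},\ldots,x_{j+n}).
\]
\item Over a field containing $\mu_m$,
\[
C(x_0^m,\ldots,x_n^m)=\sum_{\zeta\in\mu_m^n}C(x_0,\zeta_1x_1,\ldots,\zeta_nx_n).
\]
\item For $a_i\in A$, the restriction of $C(z,a_1,\ldots,a_n)\in\sL_n(X)$ to $\ff_A$ is the coefficient of $\gamma_{a_1}\cdots\gamma_{a_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cyclic symmetry is the second identity in \eqref{eq:special}, read coefficient by coefficient. Affine invariance follows from the uniqueness of $\sigma_a$. A Lie element of weight $\ge2$ does not involve the word $\gamma_a^n$. This proves (1). Taking coefficients in \eqref{eq:bracket} gives (2): the last term yields $j=0$, and the first two yield $j\ne0$.

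For (3), let $A$ contain $0$ and the $x_i^m$, and let $\tilde A$ be its inverse image under $z\mapsto z^m$. The induced map $\ff_{\tilde A}\to\ff_A$ sends $\gamma_0$ to $m\gamma_0$, $\gamma_\infty$ to $m\gamma_\infty$, and the other $\gamma_b$ to $\gamma_{b^m}$. By uniqueness it sends $u_b(D)$ to $u_{b^m}(D)$.

For (4), work over the base $X$ with the set of sections $A\cup\{z\}$. An element $D\in\ff_A\subset\fg(X)$ acts trivially on $\ff_{A\cup\{z\}}/(\gamma_z)=\ff_A$, since this action factors through $\fg(Y)$. By \eqref{eq:bracket}, $D\mapsto u_z(D)\bmod\gamma_z$ is then an endomorphism of the Lie algebra $\ff_A$. It fixes the generators, so it is the identity.
\end{proof}

We picture $x$ as a polygon with vertices $x_i$. The terms in (2) correspond to \emph{cuts}, running from a vertex to a side not containing it.

An \emph{edge} is a pair $e=(i,j)$ with $0\le i<j\le n$, and we set $x_e:=x_j-x_i$. A \emph{tree} is a sequence $\tau=(e_1,\ldots,e_n)$ of edges forming a spanning tree on $\{0,\ldots,n\}$. The two factors of a cut share exactly one vertex. Iterating (2), we thus find rational numbers $\epsilon_\tau$, independent of $x$, such that the symbol of $C(x)$ is
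\begin{equation}\label{eq:symbol}
\sum_\tau\epsilon_\tau\,x_{e_1}\otimes\cdots\otimes x_{e_n}.
\end{equation}
Terms with some $x_{e_i}=0$ are omitted.

For a field $F$ and $n\ge2$, let $\sP_n\subset\sL_n(F)$ be the span of the correlators, and let $\sP_n=0$ for $n\le1$. By (2), $\sP:=\bigoplus_n\sP_n$ is a Lie subcoalgebra of $\sL(F)/\sL_1(F)$.

\subsection{Degeneration and decomposition}
Let $F$ be a field and $R:=F[t]_{(t)}$. Section~\ref{subsec:sp} gives $\spe:\sL(F(t))\to\sL(F)$, which is the identity on $\sL(F)$.

\begin{lemma}\label{lem:deg}
Let $n\ge2$ and $x\in R^{n+1}$. If $x(0)$ is non-constant, then $\spe C(x)=C(x(0))$.
\end{lemma}

\begin{proof}
Let $A\subset R$ be the set of the $x_i$, and $\bar A\subset F$ its image. Apply section~\ref{subsec:sp} to the complement $W$ of the sections $z=a$ in $\A^1_R$. We get a map $\psi$ from the exact sequence of lemma~\ref{lem:line} for $(F,\bar A)$ to the one for $(F(t),A)$, with $\psi\gamma_{\alpha}=\sum_{a(0)=\alpha}\gamma_a$.

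Let $D\in\fg_n(F)$. By uniqueness, $\psi\sigma_\infty D=\sigma_\infty\psi D$. Put $\alpha=x_0(0)$. Define $v_a:=u_a(\psi D)-\psi u_\alpha(D)$ if $a(0)=\alpha$, and $v_a:=0$ otherwise. Applying $\psi$ to the equality $D\gamma_\alpha=[\gamma_\alpha,u_\alpha(D)]$ gives $\sum_a[\gamma_a,v_a]=0$.

Hence the coefficient of $\gamma_{x_1}\cdots\gamma_{x_n}$ in $v_{x_0}$ is invariant under cyclic permutation of $x$. Some $x_i(0)$ differs from $\alpha$, so this coefficient is zero. That is the assertion.
\end{proof}

The following relation is one of the defining relations for the Goncharov Lie coalgebra of \cite[theorem~C.a]{KRS1}.

\begin{proposition}\label{prop:dec}
Let $n\ge2$ and let $x,y\in F^{n+1}$ be non-constant. Then
\[
C(x)-C(y)=\sum_\tau\epsilon_\tau\,C\Bigl(0,\frac{x_{e_1}}{y_{e_1}},\ldots,\frac{x_{e_n}}{y_{e_n}}\Bigr),
\]
the sum being over the trees with all $y_{e_i}\ne0$.
\end{proposition}

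\begin{proof}
Put $s_e=x_e/y_e$ when $y_e\ne0$, and let $X$ be the $t$-line over $F$ with these points removed. By \eqref{eq:symbol} and lemma~\ref{lem:basic}(4), the element
\[
C(x-ty)-\sum_\tau\epsilon_\tau\,C(t,s_{e_1},\ldots,s_{e_n})\in\sL_n(X)
\]
vanishes on the kernel of $\fg(X)\to\fg(F)$. It therefore comes from $\sL_n(F)$, and its specializations at $t=0$ and $t=\infty$ agree. We compute them by lemma~\ref{lem:deg}. The first is $C(x)-\sum\epsilon_\tau C(0,s_{e_1},\ldots,s_{e_n})$; note that the $s_{e_i}$ in a tree are not all zero. After rescaling by $1/t$, the second is $C(y)-\sum\epsilon_\tau C(1,0,\ldots,0)=C(y)$.
\end{proof}

\subsection{Multiple polylogarithms}\label{subsec:Li}
Consider words $w=(u_1,n_1)\cdots(u_r,n_r)$ with $u_i\in F^\times$ and $n_i\ge1$. Put $|w|=\sum n_i$. Let $*$ be the quasi-shuffle product \cite{Ho}, in which two letters $(u,n)$ and $(u',n')$ merge to $(uu',n+n')$. Write $0^j$ for a string of $j$ zeros, and set
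\begin{gather*}
a(w):=(a_1,0^{n_1-1},\ldots,a_r,0^{n_r-1}),\qquad a_i:=(u_i\cdots u_r)^{-1},\\
\Li_j(w):=(-1)^r\bigl(C(1,0^j,a(w))-C(0,0^j,a(w))\bigr).
\end{gather*}
We extend $\Li_j$ linearly.

For the differences $C(b,x_1,\ldots,x_n)-C(a,x_1,\ldots,x_n)$, lemma~\ref{lem:basic}(2) is Goncharov's cobracket for the iterated integral from $a$ to $b$ (see \cite{CMRR}). By \cite[theorem~2.1]{GoMPL}, $\Li_0(w)$ thus has the same symbol, modulo shuffles, as the function
\[
\sum_{0<k_1<\cdots<k_r}\frac{u_1^{k_1}\cdots u_r^{k_r}}{k_1^{n_1}\cdots k_r^{n_r}}.
\]
We call the $\Li_0(w)$ \emph{multiple polylogarithms}.

The coefficients of a Lie element vanish on shuffles. This allows one to remove the leading zeros:
\begin{equation}\label{eq:zeros}
\Li_j(w)=\Li_0(\theta_jw),
\end{equation}
where $\sum_js^j\theta_j$ acts on each letter by
\[
(u,n)\mapsto\sum_{i\ge0}\binom{-n}{i}s^i\,(u,n+i).
\]
Since $C(0,x_1,\ldots,x_n)$ is cyclically symmetric, \eqref{eq:zeros} and an induction on the number of non-zero entries show that $\sP_n$ is the span of the multiple polylogarithms of weight $n\ge2$.

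\begin{lemma}\label{lem:stuffle}
For non-empty words $w,w'$ and $j\ge1$, we have $\Li_j(w*w')=0$.
\end{lemma}

\begin{proof}
The operator $\sum s^j\theta_j$ is the substitution $k^{-n}\mapsto(k+s)^{-n}$, so it is multiplicative for $*$. By \eqref{eq:zeros}, it suffices to show that $\Li_0(w*w')=0$ whenever some letter of $w$ or $w'$ has $n_i\ge2$.

Replace the elements $u_i$ occurring in $w$ and $w'$ by independent variables $z_1,\ldots,z_q$. We obtain $\xi\in\sL(Y)$, where $Y\subset\A^q_\Q$ is the complement of the hypersurfaces $z_i=0$ and $\prod_{i\in I}z_i=1$. By the product formula for the power series, the symbol of $\xi$ is a shuffle, hence zero.

These hypersurfaces have degree at most one in each variable. So over $K=\Q(z_1,\ldots,z_{q-1})$, the scheme $Y$ becomes a line with rational punctures. As the symbol of $\xi$ vanishes, lemma~\ref{lem:line} shows that $\xi$ comes from $\sL(K)$ there. It is therefore equal to its restriction to $z_q=c$, for general $c\in\Q$. This restriction again has zero symbol, and is defined off hypersurfaces of degree at most one in each variable. By induction, $\xi$ is equal to some $\xi_0\in\sL(\Q)$ on a dense open $Y'\subset Y$.

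Now specialize along lines $z=u+tc$, with $c\in\Q^q$ general, so that the generic point of the line maps to $Y'$. For $u=0$, each tuple occurring in $\xi$ has one entry with a higher order pole than all the others. Lemmas~\ref{lem:deg} and \ref{lem:basic}(1) give $\xi_0=0$. For the given $u\in(F^\times)^q$, each limiting tuple has both a zero and a non-zero entry. Lemma~\ref{lem:deg} gives $\Li_0(w*w')=\xi_0=0$.
\end{proof}

\section{Averaging}\label{sec:av}

In this section $F$ is henselian for a valuation $v$ of residue characteristic $p>0$, with valuation ring $\sO_v$. We fix $M\ge2$ with $\mu_M\subset F$. By Hensel's lemma there is an integer $c$ with
\begin{equation}\label{eq:hensel}
1+p^c\sO_v\subset F^{\times M}.\tag{$*$}
\end{equation}

\subsection{Tame functions}
The valuation $v$ induces a prime of $k:=\Q(\mu_M)\subset F$ above $p$. Let $\hat k$ be the completion and $\fo$ its ring of integers. We give $\fo^n$ its Haar probability measure.

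Consider a function defined on $(k\cap\fo)^n$ outside a finite union of hyperplanes. Call it \emph{tame} if it agrees, on an open subset of $\fo^n$ of full measure, with a locally constant function taking finitely many values. Since $k\cap\fo$ is dense in $\fo$, that function is unique almost everywhere. Hence a $\Q$-valued tame function has a real integral. The integral is linear, and invariant under $\GL_n(\Z[\mu_M])$.

The \emph{class} of an element of $F$ is its image in $F^\times/F^{\times M}\sqcup\{0\}$.

\begin{lemma}\label{lem:tame}
For $\alpha,\beta\in F$, the class of $\alpha y+\beta y'$ is a tame function of $(y,y')$.
\end{lemma}

\begin{proof}
By \eqref{eq:hensel}, the class of $y\in k^\times$ depends only on its image in the finite group $\hat k^\times/\hat k^{\times M}$. This settles the case $\alpha\beta=0$. In general, divide by whichever of $y,y'$ has the smaller valuation. It remains to treat the class of $\theta-y$, for $\theta\in F$ fixed and $y\in k\cap\fo$.

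Suppose there is an integer $m$ with $v(\theta-y)<v(p^m)$ for all such $y$. Then by \eqref{eq:hensel} the class depends only on $y$ modulo $p^{m+c}$.

If there is no such $m$, choose $y_m\in k\cap\fo$ with $v(\theta-y_m)\ge v(p^m)$ for all $m$. The $y_m$ converge to some $\hat\theta\in\fo$. For $y\ne\hat\theta$ and $m$ large, $\theta-y$ has the same class as $y_m-y$. This class is determined by the image of $\hat\theta-y$ in $\hat k^\times/\hat k^{\times M}$.
\end{proof}

\subsection{The spanning theorem}

\begin{theorem}\label{thm:span}
For $n\ge2$, the space $\sP_n$ is spanned by the $C(0,b_1^M,\ldots,b_n^M)$ with $b_i\in F$.
\end{theorem}

\begin{proof}
Let $f:\sP_n\to\Q$ be a linear form vanishing on these elements, and write $f(x)$ for $f(C(x))$. We show that $f=0$.

Suppose $x,x'$ are non-constant, and that $x_e$ and $x'_e$ have the same class for every edge $e$. In proposition~\ref{prop:dec} for $x$ and $x'$, all the ratios are $M$th powers, so $f(x)=f(x')$. Thus $f(x)$ depends only on the classes of the $x_e$.

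Fix a non-constant $x$. For a tree $\tau$, put
\[
g_\tau(z_1,\ldots,z_n):=f(0,x_{e_1}/z_1,\ldots,x_{e_n}/z_n).
\]
The differences of the entries are the $x_{e_i}/z_i$ and the $(x_{e_i}z_j-x_{e_j}z_i)/z_iz_j$. By lemma~\ref{lem:tame}, $g_\tau$ is tame. So is the function $f(y)$, where $y=(0,y_1,\ldots,y_n)$. Lemma~\ref{lem:basic}(3) gives
\[
\sum_{\zeta\in\mu_M^n}g_\tau(\zeta_1z_1,\ldots,\zeta_nz_n)
=f\bigl(0,(x_{e_1}/z_1)^M,\ldots,(x_{e_n}/z_n)^M\bigr)=0.
\]
Hence $\int g_\tau=0$.

For $y$ with distinct entries, proposition~\ref{prop:dec} reads
\[
f(x)=f(y)+\sum_\tau\epsilon_\tau\,g_\tau(y_{e_1},\ldots,y_{e_n}).
\]
As $\tau$ is a spanning tree, the map $(y_1,\ldots,y_n)\mapsto(y_{e_1},\ldots,y_{e_n})$ lies in $\GL_n(\Z)$. Integrating over $y$, we get
\[
f(x)=\int f(y)\,dy.
\]
The right-hand side is independent of $x$. Taking $x=(1,0,\ldots,0)$ shows that it is zero.
\end{proof}

\begin{definition}\label{def:powers}
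A field \emph{has enough powers} if there are integers $M$, with arbitrarily many divisors, such that the field contains $\mu_M$ and satisfies the conclusion of theorem~\ref{thm:span} for all $n\ge2$.
\end{definition}

\section{Cofreeness}\label{sec:free}

Throughout this section, $F$ is a field with enough powers. We compute the cohomology of the Chevalley-Eilenberg complex $(\Lambda^*\sP,\delta)$. Correlators of weight $\le1$ are set equal to zero.

\subsection{Series}
For $b_0,\ldots,b_m\in F$, define elements of $\prod_n\sP_n$ by
\[
\Ser(b_0;b_1,\ldots,b_m):=\sum_{j\ge0}C(b_0,0^j,b_1,\ldots,b_m),\qquad
\Tail(b_1,\ldots,b_m):=\sum_{j\ge1}C(0^j,b_1,\ldots,b_m).
\]
Let $\hat\sP$ be the tower $(\sP/\sP_{>\nu})_\nu$, considered as a pro-vector space. Let $\Fil^r\subset\hat\sP$ be the subtower spanned at each level by the series $\Ser(b_0;b_1,\ldots,b_m)$ with $m\le r$. Then $\Fil^0=0$. We say that an element of $\prod_n\sP_n$ lies in $\Fil^r$ if it does so at every level.

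\begin{lemma}\label{lem:sep}
$\sP_n\subset\Fil^{n-1}$ for all $n\ge2$.
\end{lemma}

\begin{proof}
Fix a level $\nu$, and take $M$ as in definition~\ref{def:powers} with at least $\nu$ divisors. Let $h_0,\ldots,h_{n-1}\in F$ be $M$th powers. For a divisor $\lambda$ of $M$, write $h_i=c_i^\lambda$. By lemma~\ref{lem:basic}(3),
\[
\sum_{j\ge0}\lambda^{-j}\,C(h_0,0^j,h_1,\ldots,h_{n-1})
=\sum_{\zeta\in\mu_\lambda^{n-1}}\Ser(c_0;\zeta_1c_1,\ldots,\zeta_{n-1}c_{n-1}).
\]
At level $\nu$ only the terms with $j<\nu$ contribute. Varying $\lambda$ and inverting a Vandermonde matrix, we see that each term lies in $\Fil^{n-1}$ at this level. By cyclic symmetry and the choice of $M$, the terms with $j=1$ span $\sP_n$.
\end{proof}

Since $\Tail(b_1,\ldots,b_m)=\Ser(b_m;b_1,\ldots,b_{m-1})-C(b_1,\ldots,b_m)$, we deduce
\begin{equation}\label{eq:tail}
\Tail(b_1,\ldots,b_m)\in\Fil^{m-1}.
\end{equation}
If $b_0=0$ or $b_1=0$, then $\Ser(b_0;b_1,\ldots,b_m)$ is a series $\Tail$ with $m$ arguments, and so lies in $\Fil^{m-1}$.

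Put $\Li(w):=\sum_j\Li_j(w)$. Then $\Li(w)\equiv\pm\Ser(1;a(w))$ modulo $\Fil^{|w|-1}$. Rescaling $b_0$ to $1$, we find that $\gr^m:=\Fil^m/\Fil^{m-1}$ is spanned, at each level, by the $\Li(w)$ with $|w|=m$.

\subsection{The cobracket}
The tower $\hat\sP$ is a Lie coalgebra in pro-vector spaces. We give its exterior powers the product filtration.

\begin{lemma}\label{lem:deconc}
The cobracket respects $\Fil$, and
\[
\delta\Li(w)\equiv\sum_{w=w'w''}\Li(w'')\wedge\Li(w')\pmod{\Fil^{|w|-1}},
\]
where $w'$ and $w''$ are non-empty.
\end{lemma}

\begin{proof}
We apply lemma~\ref{lem:basic}(2) to $C(b_0,0^j,b_1,\ldots,b_m)$ and sum over $j$. Call the $j$ zeros, and the $j+1$ sides between $b_0$ and $b_1$, \emph{inner}. Call the remaining vertices and sides \emph{outer}. There are four kinds of cut.

(a) \emph{Inner vertex, inner side.} One factor consists of zeros only, and vanishes.

(b) \emph{Inner vertex, outer side.} For the side following $b_l$, where $1\le l\le m$, these cuts add up to
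\[
\Tail(b_1,\ldots,b_l)\wedge\Tail(b_{l+1},\ldots,b_m,b_0).
\]
This lies in $\Fil^{m-1}$ by \eqref{eq:tail}.

(c) \emph{Outer vertex, outer side.} One factor is a correlator independent of $j$, of weight $q$ say. It lies in $\Fil^{q-1}$ by lemma~\ref{lem:sep}. The other factors add up to a series $\Ser$ in $\Fil^{m-q}$. So the term lies in $\Fil^{m-1}$.

(d) \emph{Outer vertex, inner side.} The vertex $b_0$ contributes zero. The vertex $b_l$, for $l\ge1$, contributes
\[
\Ser(b_0;b_l,\ldots,b_m)\wedge\Ser(b_l;b_1,\ldots,b_{l-1}).
\]
This lies in $\Fil^m$. It vanishes for $l=1$, and lies in $\Fil^{m-1}$ if $b_l=0$.

Now take $b_0=1$ and $(b_1,\ldots,b_m)=a(w)$. The indices $l\ge2$ with $b_l\ne0$ correspond to the factorizations $w=w'w''$, and then $(b_1,\ldots,b_m)=(b_l\cdot a(w'),a(w''))$. This gives the formula.
\end{proof}

\subsection{Vanishing of cohomology}
We need the Shirshov-Witt theorem in the following form.

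\begin{lemma}\label{lem:SW}
Let $\mathcal A$ be a $\Q$-linear abelian symmetric monoidal category with exact tensor product. Let $\ff$ be the free Lie algebra on a positively graded object $U$ of $\mathcal A$, and $\fh\subset\ff$ a graded subalgebra. Then the Chevalley-Eilenberg homology $H_i(\fh)$ vanishes for $i\ge2$.
\end{lemma}

\begin{proof}
All sums and filtrations below are finite in each degree. Let $T$ be the tensor algebra on $U$. For the Poincar\'e-Birkhoff-Witt filtration, the associated graded of the complex computing $H_*(\fh,T)$ is the Koszul complex $\Lambda^*\fh\otimes\Sym\ff$. This is the symmetric algebra on the complex $\fh\to\ff$. Since the tensor product is exact, it is a resolution of $\Sym(\ff/\fh)$. So $H_i(\fh,T)=0$ for $i>0$, and likewise for $T\otimes U$. Now use the exact sequence of $\fh$-modules $0\to T\otimes U\to T\to\mathbf 1\to0$.
\end{proof}

\begin{theorem}\label{thm:cofree}
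If $F$ has enough powers, then $H^i(\Lambda^*\sP)=0$ for $i\ge2$.
\end{theorem}

\begin{proof}
The words $w$, with the product $*$ and deconcatenation, form a graded Hopf algebra. By \cite{Ho} it is isomorphic to a shuffle Hopf algebra. Its Lie coalgebra of indecomposables $\mathcal Q$ is therefore cofree.

Let $w,w'$ be non-empty and $m=|w|+|w'|$. By lemmas~\ref{lem:stuffle} and \ref{lem:sep},
\[
\Li(w*w')=\Li_0(w*w')\in\sP_m\subset\Fil^{m-1}.
\]
Together with lemma~\ref{lem:deconc}, this shows that $\Li$ is an epimorphism $\mathcal Q\to\bigoplus_m\gr^m$ of graded Lie coalgebras in pro-vector spaces.

Apply lemma~\ref{lem:SW} in the opposite of the category of pro-vector spaces. It shows that each $\gr^m\Lambda^*\hat\sP$, and hence each $\Fil^m\Lambda^*\hat\sP$, has no cohomology in degrees $\ge2$.

Let $z\in\Lambda^i\sP$ be a cocycle of weight $n$, with $i\ge2$. By lemma~\ref{lem:sep} it is a cocycle in $\Fil^n\Lambda^*\hat\sP$. It is therefore a coboundary at every level. Taking the weight $n$ component at a level $\nu\ge n$ shows that $z$ is a coboundary in $\Lambda^*\sP$.
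\end{proof}

\section{The rank filtration}\label{sec:rank}

In this section $F$ is any field of characteristic zero and $n\ge2$. We use the rank filtration of J. Rognes \cite{Ro}. Its connection with the tensor square of the Steinberg module comes from \cite{GKRW,MPW}.

\subsection{The double Steinberg module}
Let $\St$ be the Steinberg module of $F^n$, and $\St^2:=\St\otimes\St$. We regard $\xi\in\St^2$ as a finitely supported function $\xi(\sF,\sG)$ on pairs of complete flags. Its values sum to zero when a single subspace of either flag varies.

A \emph{frame} is an ordered decomposition $\ell=(\ell_1,\ldots,\ell_n)$ of $F^n$ into lines. We write $\xi(\ell)$ for the value of $\xi$ on the opposite flags
\[
\sF_i=\ell_1+\cdots+\ell_i,\qquad\sG_i=\ell_n+\cdots+\ell_{n-i+1}.
\]
For an ordered basis $v$, let $[v_1,\ldots,v_n]\in\St$ be the apartment class. Following \cite{CRR}, put
\[
I(v):=[v_1,\ldots,v_n]\otimes[v_n,v_{n-1}-v_n,\ldots,v_1-v_2].
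\]
Set $v_0=0$, so that $v_e$ is defined for each edge $e$. A linear form $h$ is \emph{generic for $v$} if all $h(v_e)$ are non-zero. For a tree $\tau$ we then have the basis
\[
v^{\tau,h}:=\bigl(v_{e_1}/h(v_{e_1}),\ldots,v_{e_n}/h(v_{e_n})\bigr).
\]

We identify ordered bases with $\GL_n(F)$. That the $I(v)$ generate $\St^2$ is due to Charlton-Radchenko-Rudenko \cite{CRR}, and the presentation below is a variant of one in \cite{KRS1}. We give a direct proof.

\begin{proposition}\label{prop:St}
The map $I:\Q[\GL_n(F)]\to\St^2$ is surjective. There are integers $\eta_\tau$, independent of $F$ and with sum $1$, such that its kernel is spanned by the elements
\[
r(v,h):=(v)-\sum_\tau\eta_\tau\,(v^{\tau,h}),\qquad h\text{ generic for }v.
\]
If $h'$ is generic for $v$ and for all the $v^{\tau,h}$, then
\begin{equation}\label{eq:cocycle}
r(v,h')=r(v,h)+\sum_\tau\eta_\tau\,r(v^{\tau,h},h').
\end{equation}
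\end{proposition}

\begin{proof}
Fix $h\ne0$. Let $\St^2_h$ be the space of $\xi$ supported on pairs with $\sF_1\not\subset\ker h$. Call a frame \emph{transverse} if none of its lines lies in $\ker h$.

\emph{Step 1. A non-zero $\xi\in\St^2_h$ is non-zero on some transverse frame.} By the Solomon-Tits theorem, an element of $\St$ is determined by its values on the flags opposite to a given flag. So $\xi(\ell)\ne0$ for some frame $\ell$. Choose $\ell$ with as few lines in $\ker h$ as possible, and then with the first such line as early as possible.

Suppose this line is $\ell_{i+1}$; necessarily $i\ge1$. For lines $a,b\subset\ell_i+\ell_{i+1}$, let $c(a,b)$ be the value of $\xi$ obtained on replacing $\sF_i$ by $\sF_{i-1}+a$ and $\sG_{n-i}$ by $\sG_{n-i-1}+b$. For $a\ne b$, this is the value on the frame with $a,b$ in positions $i,i+1$. The rows and columns of $c$ sum to zero, so
\[
\sum_{b\ne\ell_i}c(\ell_i,b)=\sum_{b\ne\ell_i}c(b,\ell_i).
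\]
By the choice of $\ell$, every term other than $c(\ell_i,\ell_{i+1})=\xi(\ell)$ vanishes. This is a contradiction, so $\ell$ is transverse.

\emph{Step 2. The values of $I(v)$.} On the support of $I(v)$, each $\sF_i$ is spanned by some of the $v_j$, and each $\sG_j$ by some of the $v_e$. Their intersection is then spanned by vectors $v_e$. So $I(v)$ vanishes on all frames except those of the form $(Fv_{e_1},\ldots,Fv_{e_n})$ with $\tau$ a tree. Let $\eta_\tau$ be its value there.

Suppose that $h(w_i)=1$ for all $i$. A transverse frame in the support of $I(w)$ consists of the lines $Fw_i$. The only spans of vectors among $w_n,w_{n-1}-w_n,\ldots,w_1-w_2$ which are sums of these lines are the $Fw_n+\cdots+Fw_j$. Hence $I(w)\in\St^2_h$ takes the value $1$ on $(Fw_1,\ldots,Fw_n)$, and $0$ on all other transverse frames.

\emph{Step 3. Conclusion.} By steps 1 and 2, the $I(w)$ with all $h(w_i)=1$ form a basis of $\St^2_h$. The coordinates in this basis are the values on transverse frames. Every $\xi$ lies in some $\St^2_h$, so $I$ is surjective. If $h$ is generic for $v$, we get $I(v)=\sum\eta_\tau I(v^{\tau,h})$.

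Given an element of the kernel, choose $h$ generic for all bases occurring in it. Modulo the $r(v,h)$, it is supported on bases $w$ with all $h(w_i)=1$, and so is zero. Similarly, the difference of the two sides of \eqref{eq:cocycle} lies in the kernel and is supported on bases with all $h'(w_i)=1$.

Finally, the two apartments in $I(v)$ have exactly one flag in common. So the invariant form $\xi\mapsto\sum_\sF\xi(\sF,\sF)$ takes the same non-zero value on all the $I(v)$. This gives $\sum\eta_\tau=1$.
\end{proof}

It follows that $H_0(\GL_n(F),\St^2)$ is one-dimensional, spanned by the class of the standard basis. The group $H_1(\GL_n(F),\St^2)$ is then the group of coinvariants of $\ker I$, and is spanned by the classes of the $r(v,h)$.

\subsection{$K$-theory modulo line bundles}
Let $\sC$ be the category of stacks $Y\times BG$, where $Y$ is a scheme and $G$ is an extension of a product $\prod_i\GL_{m_i}$ by a unipotent group over $\Q$. We extend $\sN$ to $\sC$ by descent. Then $\sN(Y\times BG)$ is the polynomial algebra over $\sN(Y)$ on the Chern classes, which have weights at most $\max m_i$.

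We work with presheaves of rational spectra on $\sC$, graded homologically. Let $K$ be the rational $K$-theory of vector bundles, and put
\[
\bN:=\prod_{m\ge0}\sN(m)[2m],\qquad\bar\bN:=\prod_{m\ge0}\bar\sN(m)[2m],\qquad\Phi:=L(\bar\sN)(n)[2n].
\]
Here $\bar\sN$ and $L$ are formed on each object of $\sC$ separately. The Chern character is a map $K\to\bN$ of presheaves of $E_\infty$-rings, and is an equivalence on $F$ \cite[corollary~14.2.17, theorem~16.1.4]{CD}.

Let $\Pic$ be the presheaf of groupoids of line bundles, represented by $B\G_m$. Its chains $\Lambda$ form a presheaf of $E_\infty$-rings mapping to $K$. For a $\Lambda$-module $E$, put $\bar E:=E\otimes_\Lambda\Q$.

Since $\sN(\sY\times B\G_m)$ is obtained from $\sN(\sY)$ by adjoining one generator of weight one, the presheaves $\bar\bN$ and $\Phi$ take the same value on $\sY\times B\G_m$ as on $\sY$. Writing $\bar E$ as the realization of the $E\otimes\Lambda^{\otimes q}$, we obtain
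\begin{equation}\label{eq:inv}
\Map(\bar E,\Phi)\xrightarrow{\sim}\Map(E,\Phi).
\end{equation}
For the same reason, the space of maps of $E_\infty$-monoids from $\Pic$ to the multiplicative monoid of $\bar\bN$ is contractible. So $\Lambda\to\bar\bN$ factors through $\Q$, and the Chern character induces a map $\bar K\to\bar\bN$.

\begin{lemma}\label{lem:Kbar}
$\bar K(F)\to\bar\bN(F)$ is an equivalence.
\end{lemma}

\begin{proof}
The complexes $\sN(F)(m)$ and $\bar\sN(F)(m)$ have no cohomology above degree $m$, so both products are direct sums. The algebra $\Lambda(F)$ is free on $F^\times\otimes\Q$ in degree one, and the Chern character identifies these generators with $\sN(F)(1)[2]$. Thus $\bar K(F)\simeq\bar\bN(F)$ for the tautological factorization of $\Lambda(F)\to\bar\bN(F)$ through $\Q$.

Two such factorizations differ by an element of $\Hom(F^\times,\pi_2\bar\bN(F))$. But $\pi_2\bar\bN(F)$ is the cokernel of $\Lambda^2F^\times\otimes\Q\to K_2(F)\otimes\Q$, which is zero.
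\end{proof}

\subsection{Indecomposable classes}

\begin{theorem}\label{thm:rank}
The map $H^i(\bar\sN(F)(n))\to H^i(L(\bar\sN(F))(n))$ is zero for $i\ge2$. For $i=1$, its image is contained in $\sP_n$.
\end{theorem}

\begin{proof}
Let $S_\bullet S_\bullet$ be the twice iterated Waldhausen construction on vector bundles. Its realization is the second delooping of the $K$-theory space. Let $E$ be its reduced chains, shifted down by two. Tensoring with line bundles makes $E$ a $\Lambda$-module, with a $\Lambda$-linear map $E\to K$.

For a connected spectrum $Z$, the map $\Sigma^\infty\Omega^\infty Z\to Z$ has a natural rational section, given by the logarithm of the tautological map from $Z$ to the units of $\Q[\Omega^\infty Z]$. So $E\to K$ has a $\Lambda$-linear section. By lemma~\ref{lem:Kbar}, $\bar E(F)\to\bar\bN(F)$ is surjective on homology. It thus suffices to compute the image of $H_{2n-i}(\bar E(F))$ in $H_{2n-i}(\Phi(F))$.

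\emph{Step 1. Small rank.} Filter $E$ by the total rank of the bifiltered bundle. The presheaf $S_pS_q$ is a disjoint union of stacks $BG$, indexed by the $p\times q$ matrices of ranks of the bigraded pieces. If the total rank is less than $n$, all Chern classes have weight less than $n$, and so $\Phi(BG)=\Phi(\Q)$.

By Yoneda's lemma, $\Map(E_{<n},\Phi)=\Map(c,\Phi(\Q))$, where $c$ is the similarly shifted chain complex of the bisimplicial set of these matrices. A non-degenerate matrix has no zero row or column, so $c$ lives in degrees $\le2n-4$. On the other hand, $\Phi(\Q)$ is concentrated in degree $2n-1$. Hence $E_{<n}\to\Phi$ is null. By \eqref{eq:inv}, $\bar E\to\Phi$ factors through a map of presheaves
\[
\phi:\bar E/\bar E_{<n}\to\Phi.
\]

\emph{Step 2. Large rank.} Over a field, an object of $S_pS_q$ is a vector space with two flags. By the Solomon-Tits theorem, the rank $m$ graded piece of $E(F)$ has homology
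\[
H_d(\gr_mE(F))=H_{d-2m+2}\bigl(\GL_m(F),\St(F^m)^{\otimes2}\bigr).
\]
Passing from a $\Lambda(F)$-module $E'$ to $\bar E'$ adds terms $E'\otimes\Sym^q(F^\times\otimes\Q[2])$ with $q\ge1$. So the homology of $(\bar E/\bar E_{<n})(F)$ vanishes below degree $2n-2$. In degrees $2n-2$ and $2n-1$, it is a quotient of $H_0(\GL_n(F),\St^2)$ and of $H_1(\GL_n(F),\St^2)$, respectively.

This proves the theorem for $i\ge3$. For $i=2$, the generator of $H_0$ is defined over $\Q$, and $H_{2n-2}(\Phi(\Q))=0$.

\emph{Step 3. The case $i=1$.} We must show that $\phi(r(v,h))\in\sP_n$. In the coinvariants we may take $v$ to be the standard basis. Put $x_j=h(v_j)$ and $x_0=0$. Let $R=\Q[x_1,\ldots,x_n][\prod_ex_e^{-1}]$ be the corresponding universal ring.

The $v^{\tau,h}$ are bases of $R^n$. The elements $I(v)$ and $I(v^{\tau,h})$ are therefore top-dimensional cycles in the bisimplicial set of bifiltrations of $R^n$. The relation $I(v)=\sum\eta_\tau I(v^{\tau,h})$ holds there, because it holds over the fraction field. Since $\sum\eta_\tau=1$, it defines a class in $H_1$ of $\GL_n(R)$ with coefficients in the top cycles, and hence a class in $H_{2n-1}(\gr_nE(R))$. This specializes to the class of $r(v,h)$. So $\phi(r(v,h))$ is the value at $x$ of one fixed element of $\sL_n(R)$.

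Now $\Spec R$ is an iterated punctured line over $\Q$. By lemmas~\ref{lem:line} and \ref{lem:basic}(4), $\sL_n(R)$ is spanned by correlators and $\sL_n(\Q)$. Hence the image $\kappa$ of $\phi(r(v,h))$ in $\sL_n(F)/\sP_n$ is independent of $v$ and $h$. Applying $\phi$ to \eqref{eq:cocycle} gives $\kappa=\kappa+\sum_\tau\eta_\tau\kappa=2\kappa$. So $\kappa=0$.
\end{proof}

\section{The $K(\pi,1)$ property}\label{sec:main}

It remains to combine theorems~\ref{thm:span}, \ref{thm:cofree} and \ref{thm:rank}.

\subsection{The minimal model}

\begin{theorem}\label{thm:main}
Let $F$ be a field of characteristic zero with enough powers. Then $\sN(F)$ is bar connective, $\sL_n(F)=\sP_n$ for all $n\ge2$, and $\sL(F)/\sL_1(F)$ is cofree.
\end{theorem}

\begin{proof}
In weight one, $\sN(F)$ is $F^\times\otimes\Q[-1]$. Let $\Sym V$ be a minimal model of $\bar\sN(F)$. We show by induction on $n\ge2$ that $V^i(n)=0$ for $i\ge2$, and that $V^1(n)=\sP_n$.

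Let $B\subset\Sym V$ be the sub-cdga generated in weights less than $n$. Let $J\subset B$ be the ideal generated by the generators of degree $\le0$. Since $d$ is decomposable, $J$ is stable under $d$. By induction, $B/J=\Lambda^*\sP_{<n}$.

We claim that $H^i(J(n))=0$ for $i\ge2$. Filter $J(n)$ by the powers of $J$, and then filter each quotient by the total weight of the factors of degree $\le0$. These filtrations are finite. The graded pieces are sums of complexes $(\Lambda^*\sP)(m)\otimes U$, where $m<n$ and $U$ has zero differential and lies in degrees $\le0$. The claim follows from theorem~\ref{thm:cofree}. Consequently
\begin{equation}\label{eq:inj}
H^i(B(n))\to H^i\bigl((\Lambda^*\sP_{<n})(n)\bigr)\quad\text{is injective for }i\ge2.
\end{equation}
In weight $n$, the complexes $\Lambda^*\sP_{<n}$ and $\Lambda^*\sP$ differ only in degree one. So $H^i(B(n))=0$ for $i\ge3$.

Let $\xi\in V^i(n)$ with $i\ge2$. Then $d\xi$ is a cocycle of degree $\ge3$ in $B(n)$, so $d\xi=db$ for some $b\in B(n)$. The cocycle $\xi-b$ projects to $\xi$. By theorem~\ref{thm:rank}, $\xi=0$.

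Let $\xi\in V^1(n)$. The image of $d\xi$ in $\Lambda^2\sP$ is a cocycle. By theorem~\ref{thm:cofree}, it is also the image of $d\pi$ for some $\pi\in\sP_n$. By \eqref{eq:inj}, $d(\xi-\pi)=db$ with $b\in B(n)$. Theorem~\ref{thm:rank}, applied to the cocycle $\xi-\pi-b$, gives $\xi-\pi\in\sP_n$. This completes the induction.

Thus $\sL(F)/\sL_1(F)=\sP$. This is a positively graded Lie coalgebra with $H^2=0$, hence is cofree.
\end{proof}

\subsection{Henselian fields}

\begin{corollary}\label{cor:main}
Let $F$ be a field of characteristic zero, henselian for a valuation of positive residue characteristic, and containing infinitely many roots of unity. Then $\sN(F)$ is bar connective, $\sL(F)$ is spanned by multiple polylogarithms, and $\sL(F)/\sL_1(F)$ is cofree.
\end{corollary}

\begin{proof}
Either $F$ contains $\mu_\ell$ for infinitely many primes $\ell$, or it contains $\mu_{\ell^\infty}$ for some $\ell$. In both cases it contains $\mu_M$ for integers $M$ with arbitrarily many divisors. By theorem~\ref{thm:span}, $F$ has enough powers, and theorem~\ref{thm:main} applies. Multiple polylogarithms span $\sP_n$ by section~\ref{subsec:Li}, and in weight one they are, up to sign, the classes of the elements $1-u$.
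\end{proof}

\begin{corollary}\label{cor:derived}
If in addition $F$ satisfies Beilinson-Soul\'e vanishing, then $D^b(\MT(F))\simeq\DMT(F)$. In particular, for all $i$ and $n$,
\[
H^i(F,\Q(n))\cong\Ext^i_{\MT(F)}(\Q,\Q(n))\cong H^i\bigl((\Lambda^*\sL(F))(n)\bigr).
\]
\end{corollary}

\begin{proof}
The minimal model of $\sN(F)$ is now generated in degree one, so it is $\Lambda^*\sL(F)$. For such a cdga, the homotopy category of finite cell modules is the bounded derived category of finite dimensional graded comodules \cite[part~IV]{KM}. Spitzweck's theorem identifies the former category with $\DMT(F)$, and its heart with $\MT(F)$ \cite{LeH}.
\end{proof}

\subsection{The rational function field}
For the last statement we use the filtration by degree from Milnor's computation of $K^M_*(F(t))$ \cite{Mi}.

\begin{corollary}\label{cor:Ft}
For $F$ as in corollary~\ref{cor:main}, $\sN(F(t))$ is bar connective.
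\end{corollary}

\begin{proof}
We have $\sN(\A^1_F)=\sN(F)$, and bar connectivity is preserved by filtered colimits. We remove the closed points of $\A^1_F$ in order of increasing degree. It suffices to treat the following step. Let $U$ be a localization of $\A^1_F$ with no closed points of degree less than $d$, and with $\sN(U)$ bar connective. Let $U'$ be the complement in $U$ of a closed point of degree $d$, with residue field $F'$. We show that $\sN(U')$ is bar connective.

Corollary~\ref{cor:main} applies to $F'$. Lift the elements of $F'$ to polynomials of degree less than $d$. Any difference of two lifts is zero or a unit on $U$. So every correlator over $F'$ lifts to $U$, and $\sL(U)\to\sL(F')$ is surjective.

By \eqref{eq:tri}, the minimal model of $\sN(F')\otimes_{\sN(U)}\Q$ is generated in degrees $\le0$. This cdga therefore has no cohomology in positive degrees. Up to a shift of weights, localization gives a triangle of $\sN(U)$-modules
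\[
\sN(U)\to\sN(U')\to\sN(F')[-1]\to\sN(U)[1].
\]
Hence $\sN(U')\otimes_{\sN(U)}\Q$ has no cohomology in degrees $\ge2$, and is bar connective. By \eqref{eq:tri} again, so is $\sN(U')$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ay} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque 314, 315 (2007).

\bibitem{BK} S. Bloch and I. Kriz, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994), 557--605.

\bibitem{Bol} V. Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree}, preprint (2024).

\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 235--272.

\bibitem{CGRR} S. Charlton, H. Gangl, D. Radchenko and D. Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, arXiv:2210.11938.

\bibitem{CMRR} S. Charlton, A. Matveiakin, D. Radchenko and D. Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.

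\bibitem{CRR} S. Charlton, D. Radchenko and D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.

\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics, 2019.

\bibitem{Dr} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\bar\Q/\Q)$}, Algebra i Analiz 2 (1990), no.~4, 149--181.

\bibitem{EL} H. Esnault and M. Levine, \emph{Tate motives and the fundamental group}, preprint (2007).

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem{GoGal} A. Goncharov, \emph{Polylogarithms and motivic Galois groups}, in: Motives (Seattle, 1991), Proc. Sympos. Pure Math. 55, part 2 (1994), 43--96.

\bibitem{GoICM} A. Goncharov, \emph{Polylogarithms in arithmetic and geometry}, in: Proceedings of the ICM (Z\"urich, 1994), 374--387.

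\bibitem{GoMPL} A. Goncharov, \emph{Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.

\bibitem{GoCor} A. Goncharov, \emph{Hodge correlators}, arXiv:0803.0297.

\bibitem{Ho} M. Hoffman, \emph{Quasi-shuffle products}, J. Algebraic Combin. 11 (2000), 49--68.

\bibitem{KM} I. Kriz and J. P. May, \emph{Operads, algebras, modules and motives}, Ast\'erisque 233 (1995).

\bibitem{KRS1} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem{KRS2} A. Kupers, D. Rudenko and I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.

\bibitem{LeT} M. Levine, \emph{Tate motives and the vanishing conjectures for algebraic $K$-theory}, in: Algebraic $K$-theory and algebraic topology, Kluwer, 1993, 167--188.

\bibitem{LeH} M. Levine, \emph{Mixed motives}, in: Handbook of $K$-theory, Springer, 2005, 429--521.

\bibitem{LeTub} M. Levine, \emph{Motivic tubular neighborhoods}, Doc. Math. 12 (2007), 71--146.

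\bibitem{MPW} J. Miller, P. Patzt and J. Wilson, \emph{On rank filtrations of algebraic $K$-theory and Steinberg modules}, preprint (2023).

\bibitem{Mi} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970), 318--344.

\bibitem{Po} L. Positselski, \emph{Mixed Artin-Tate motives with finite coefficients}, Mosc. Math. J. 11 (2011), 317--402.

\bibitem{Ro} J. Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory}, Topology 31 (1992), 813--845.

\end{thebibliography}

\end{document}
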